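# Exponential mixing of accessible conservative diffeomorphisms with one-dimensional center

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $C^\infty$ volume preserving, accessible, partially hyperbolic diffeomorphism with one-dimensional center has exponential decay of correlations. There is no restriction on the dimension or on the center Lyapunov exponent, and no assumption on the regularity of the invariant foliations or the integrability of the center bundle. For non-zero center exponent this is a theorem of J. Yang. For zero exponent we deduce it from an uncertainty principle: a function constant on stable plaques and a function constant on unstable plaques are almost orthogonal at high frequencies.

## 1. Introduction and statement of results

Hopf's argument derives ergodicity from the geometry of stable and unstable leaves. Pugh and Shub proposed accessibility as the condition that makes it work beyond uniform hyperbolicity. For one-dimensional center this was confirmed in [BW, HHU]: accessible conservative $C^2$ diffeomorphisms are ergodic, and even Kolmogorov. The argument gives no rate of mixing, and obtaining one is a well-known problem (see [W] and [TZ2, §1.1]).

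**Definition 1.1.** A diffeomorphism $f$ preserving a probability $m$ has *exponential decay of correlations* if for every $\vartheta\in(0,1]$ there are $C,c>0$ such that
$$\Big|\int\varphi\circ f^n\,\psi\,dm-\int\varphi\,dm\int\psi\,dm\Big|\le Ce^{-cn}\|\varphi\|_{C^\vartheta}\|\psi\|_{C^\vartheta}\qquad(n\ge0).$$

Our main result says that accessibility alone is enough.

**Theorem A.** *Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism of a closed connected manifold $M$, with one-dimensional center, preserving a smooth probability volume $m$. If $f$ is accessible, then it has exponential decay of correlations.*

Partial hyperbolicity is meant in the pointwise sense. There is an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s$ contracted, $E^u$ expanded, and $E^c$ dominated between them. Accessibility means that any two points are joined by a finite chain of stable and unstable leaves. In this setting it is $C^1$ open [Di], so the conclusion persists under $C^1$ small, smooth, conservative perturbations.

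### 1.1. Diffeomorphisms with vanishing center exponent

Put $\lambda^c=\int\log\|Df|_{E^c}\|\,dm$. Our starting point is the following result, obtained through the theory of mostly expanding center.

**Theorem 1.2** (Yang [Y, Theorem A]). *Under the hypotheses of Theorem A, if $\lambda^c\ne0$, then $f$ has exponential decay of correlations. Here $C^2$ regularity suffices.*

We treat the remaining case $\lambda^c=0$. It contains time-one maps of Anosov flows and circle extensions of Anosov diffeomorphisms, as well as maps whose center derivative fluctuates along orbits.

Earlier results in this case use additional structure. Dolgopyat [D1] treated Anosov flows with $C^1$ strong foliations, and in [D2] compact group extensions. Liverani [L] treated contact flows, and Butterley and War [BuW] treated flows with $C^1$ stable bundle. Tsujii [T] and Tsujii and Zhang [TZ1] treated three-dimensional flows. The closest work is [TZ2], which proves exponential mixing near the time-one map of a generic volume preserving Anosov flow in dimension three.

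In Theorem A there is in general no center foliation and no Markov partition. The dynamics along the strong leaves is not conformal, and the holonomies are only Hölder.

### 1.2. An uncertainty principle

Let $\mathbb B$ be a small coordinate ball and $d=\dim M$. The *plaques* of $\mathbb B$ are its intersections with local stable and unstable leaves. Let $\chi,\chi'$ be Lipschitz functions supported in the concentric ball of half the radius. Let $\zeta\in C_c^\infty(\mathbb R^d)$ have integral zero, and put $\zeta_b=b^d\zeta(b\,\cdot)$. For $F$ constant on stable plaques and $G$ constant on unstable plaques, set
$$\mathcal E_b(F,G)=\int\chi F\cdot\big(\zeta_b*(\chi'G)\big)\,dm .$$

**Theorem B.** *Let $f$ be as in Theorem A, with $\lambda^c=0$. There is $\eta>0$ such that for all large $b$,*
$$|\mathcal E_b(F,G)|\le Cb^{-\eta}\|F\|_{L^2}\|G\|_{L^\infty}.$$

Thus averaging along unstable plaques and then along stable plaques produces a function with positive Sobolev regularity.

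### 1.3. Structure of the paper

Section 2 contains basic estimates, including large deviations for $m$. The density argument there is modelled on the juliennes of [BW]. Section 3 shows that $E^s\oplus E^u$ is non-integrable to a finite order at most points. Its dichotomy between smooth and rough bundles, and its use of Journé's interpolation [J], come from [T, TZ1]; see also [EPZ].

Section 4 contains the main new tool. It controls smooth functions of the jets of stable leaves on dynamical balls, and replaces the normal forms used in dimension three.

Section 5 turns this control into cancellation by Dolgopyat's mechanism [D1], arranged as an induction on scales as in Dyatlov and Jin [DJ]. Theorems B and A are proved in Sections 6 and 7.

### 1.4. On the regularity assumption

Sections 3 and 4 use derivatives of high order, and we make no claim in finite smoothness. Several constants come from compactness, so the rate of mixing is not explicit.

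## 2. Preliminary

### 2.1. Conventions

Throughout, $f$ is as in Theorem A, $d_s=\dim E^s$ and $d_u=\dim E^u$. By [BW], $m$ is mixing. We write $X\lesssim Y$ for $|X|\le CY$. The constants $C$ and $c$ may depend on $f$ and on parameters chosen earlier, but not on points, scales or times. Every statement has a counterpart for $f^{-1}$, which we use freely.

Put $\gamma_i(z)=\|Df^i|_{E^c(z)}\|$ for $i\in\mathbb Z$, and $\nu_i(z)=\prod_{k<i}\|Df|_{E^s(f^kz)}\|$ for $i\ge0$. Passing to an iterate and an adapted metric, we assume
$$\nu_1\le e^{-10}\min\{1,\gamma_1\},\qquad\|(Df|_{E^u})^{-1}\|\le e^{-10}\min\{1,\gamma_1^{-1}\}.$$
The Jacobians of $f^i$ along the strong leaves satisfy $J^s_i\gamma_iJ^u_i\asymp1$.

Fix $R=100$. We scale the metric so that, on all the balls used below, it is almost Euclidean and the three bundles are almost constant and orthogonal. The ball $\mathbb B$ then has radius $1$. The *chart at $z$* is the exponential chart with coordinates $(u,s,t)$ along $E^u(z),E^s(z),E^c(z)$. We orient $E^c$ locally and transport the orientation by $f$.

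We denote local leaves by $S(z)$ and $U(z)$, leaf balls by $W^s_r(z)$ and $W^u_r(z)$, and put
$$B^u_j(z,r)=f^{-j}W^u_r(f^jz).$$

We use the following standard facts [HPS, BDV]. Local leaves are $C^\infty$ graphs with uniform bounds. For some $\theta\in(0,1/2]$, the bundles and the local leaves are $\theta$-Hölder in the base point. In a foliation box, $m$ is the integral of leaf volumes with positive $\theta$-Hölder densities against a transverse measure $\hat m$. This measure is comparable to Lebesgue measure on transversals. Products of positive Hölder functions along exponentially close orbits have bounded distortion.

For every $N$, an unstable leaf has nested partitions into *cubes* of depths $0,\dots,N$, such that each cube $A$ of depth $j$ satisfies
$$W^u_{1/10}(y)\subset f^jA\subset W^u_2(y)\quad\text{for some }y.$$
To construct them, as in [Ch], take at depth $j$ the Voronoi cells of a maximal $1$-separated set in the $j$-th image of the leaf. Then, going up from depth $N$, group the cubes of depth $j+1$ according to the cell of depth $j$ containing their center. Each child carries a definite fraction of the volume of its parent. Stable cubes are defined using $f^{-1}$.

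### 2.2. Center displacement

For nearby points let $a(z,y)$ be the $t$-coordinate of $y$ in the chart at $z$. If local leaves $S$ and $U$ pass near $z$, their projections to the $(u,s)$-plane cross once. Let $t_z(S,U)$ be the height of $U$ minus the height of $S$ above the crossing. Leaves have slope $O(\rho^\theta)$ in $B(z,\rho)$. Hence, if $z'\in S$ and $y'\in U$ lie in that ball and $d(z',y')\le r$, then
$$t_z(S,U)=a(z',y')+O(r\rho^\theta).\tag{2.1}$$
Define $t(S,U)=a(z',y')$ for a closest pair $(z',y')\in S\times U$. Then $|t(S,U)|$ is comparable to the distance from $S$ to $U$. Any pair at distance at most $r$ gives the same value up to $O(r^{1+\theta})$.

Given $z$, $r$ and $N$, put $r_i=r\gamma_i(z)$. We say that $y$ *follows* $z$ if $d(f^iy,f^iz)\lesssim r_i$ for $0\le i\le N$.

**Lemma 2.1.** *Suppose $\sum_{i\le N}r_i^\theta\le\epsilon$, with $\epsilon$ small.*

*(a) If $d(y,z)\lesssim r$, some point of $U(y)$ follows $z$.*

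*(b) If $y$ follows $z$, then $a(f^Nz,f^Ny)=\gamma_N(z)\big(a(z,y)+O(\epsilon r)\big)$.*

*(c) If $y$ follows $z$ and $\nu_N(z)\le\epsilon r_N$, then for each $z'\in W^s_R(z)$ there is $y'\in S(y)$ with $d(z',y')\lesssim r$ and*
$$a(z',y')=\frac{\gamma_N(z)}{\gamma_N(z')}\,a(z,y)+O(\epsilon r).$$

*Proof.* (a) Choose $y_0\in U(y)$ and $y_{i+1}\in U(fy_i)$ so that $y_i$ has $u$-coordinate zero in the chart at $f^iz$. In the norm $\max(|s|,|t|)$,
$$|y_{i+1}|\le\gamma_1(f^iz)|y_i|+C|y_i|^2 .$$
So $|y_i|\lesssim r_i$ and $d(fy_i,y_{i+1})\lesssim r_i^2$. By domination, the orbit of $f^{-N}y_N$ is at time $i$ within $C\sum_{k\ge i}r_k^2r_i/r_{k+1}\lesssim r_i$ of $y_i$.

(b) At each step the displacement is multiplied by $\gamma_1(f^iz)$, with an error $O(r_i^2)$.

(c) We have $d(f^Nz,f^Nz')\lesssim\epsilon r_N$ and $\gamma_i(z')\asymp\gamma_i(z)$. By (a) for $f^{-1}$, some $y''\in S(f^Ny)$ follows $f^Nz'$ backwards for $N$ steps. By (2.1),
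$$a(f^Nz',y'')=a(f^Nz,f^Ny)+O(\epsilon r_N).$$
Put $y'=f^{-N}y''$ and apply (b) to both pairs. The orbits of $y$ and $y'$ stay close up to time $N$, so $y'\in S(y)$. ∎

Let $N(z,r)$ be the first $N$ with $\nu_N(z)\le r\gamma_N(z)$. For $i<N(z,r)$ we have $r_i\le\min\{e^{-10i},C^ir\}$. So (a) applies with $N=N(z,r)$ at every point, once $r$ is small.

### 2.3. Sections along unstable leaves

Consider a smooth vector bundle over $M$ with a smooth invertible lift of $f$. For a section $\sigma$ over $W^u_R(z)$, write $\sigma_j=f^j_*\sigma$. Let $\|\sigma\|_{\ell,z}$ be its $C^\ell$ norm on that ball. Here $C^\ell$ means that the derivatives of order $\ell-1$ are Lipschitz, so that balls are closed under uniform convergence.

One push-forward multiplies the derivatives of order $\ell$ by at most $Ce^{-10\ell}$, with $C$ independent of $\ell$, and adds lower order terms. Interpolating these terms and iterating gives, for every $\rho\ge1$ and all large $\ell$,
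$$\|\sigma_j\|_{\ell,f^jz}\lesssim e^{-\rho j}\|\sigma\|_{\ell,z}+\sum_{i\le j}e^{-\rho(j-i)}\|\sigma_i\|_{0,f^iz}.\tag{2.2}$$
In particular $\|\sigma_j\|_{\ell,f^jz}\le C_\ell e^{C_0j}\|\sigma\|_{\ell,z}$, with $C_0$ independent of $\ell$.

### 2.4. Gibbs $u$-states and large deviations

A *Gibbs $u$-state* is an invariant probability with absolutely continuous conditional measures on unstable leaves. These measures form a compact convex set, and their densities on plaques are uniformly bounded above and below [BDV, §11.2].

We also use the following large deviation bound [D3]; see also [CYZ] and [Y, §9]. Let $\varphi$ be Hölder and $\varepsilon>0$. The set where the $n$-th Birkhoff average of $\varphi$ is at distance at least $\varepsilon$ from $\{\int\varphi\,d\mu:\mu\text{ a Gibbs }u\text{-state}\}$ has volume $O(e^{-cn})$.

**Lemma 2.2.** *If $\mu$ is a Gibbs $u$-state of both $f$ and $f^{-1}$, then $\mu=m$.*

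*Proof.* Put $\Theta(z,r)=\mu(B(z,r))/r^d$. Suppose $\sum_{i\le N}r_i^\theta$ is small, and let
$$Y=\{y:d(f^iy,f^iz)\le Cr_i\text{ for }0\le i\le N\},$$
with $C$ large. By bounded distortion, $Y$ has leaf volume $\lesssim r_N^{d_u}/J_N^u(z)$ in each unstable plaque. By Lemma 2.1(a), the reverse bound holds in every plaque meeting $B(z,r)$. Hence
$$\mu(B(z,r))\lesssim\mu(Y)\,J^u_N(z)\,\gamma_N(z)^{-d_u}\lesssim\mu(B(z,C'r)).$$
In the same way, using stable plaques at time $N$,
$$\mu(B(f^Nz,r_N))\lesssim\mu(Y)\,\gamma_N(z)^{d_s}/J^s_N(z)\lesssim\mu(B(f^Nz,C'r_N)).$$
Since $J^s_N\gamma_NJ^u_N\asymp1$, we get
$$\Theta(z,r)\lesssim\Theta(f^Nz,C'r_N),\qquad\Theta(f^Nz,r_N)\lesssim\Theta(z,C'r).$$

Take $z'\in W^s_1(z)$ and $N=N(z,r)$. Then $d(f^Nz,f^Nz')\lesssim r_N$, so $\Theta(z',r)\lesssim\Theta(z,C''r)$. The same holds along unstable leaves. Thus the set where $\limsup_{r\to0}\Theta(z,r)<\infty$ is saturated by both foliations. It has full volume, so by accessibility it is $M$. Hence $\mu\ll m$, and $\mu=m$ by ergodicity. ∎

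**Proposition 2.3.** *For continuous $\varphi$ and $\varepsilon>0$, the set where the $n$-th Birkhoff average of $\varphi$ differs from $\int\varphi\,dm$ by more than $\varepsilon$ has volume $O(e^{-cn})$.*

*Proof.* Fix a neighborhood of the set of Gibbs $u$-states. Its complement is covered by finitely many half-spaces, defined by Lipschitz functions, that stay away from this set. So the empirical measure of $z,\dots,f^{n-1}z$ lies in the neighborhood, outside a set of volume $O(e^{-cn})$. Since $m$ is invariant, the same is true for the Gibbs $u$-states of $f^{-1}$. The two compact sets meet only in $m$. ∎

## 3. Quantitative non-integrability

Write $E^{su}=E^s\oplus E^u$. We call $z$ *$(r,K)$-flat* if $|t_z(S(p),U(q))|\le r^K$ for all $p\in W^u_r(z)$ and $q\in W^s_r(z)$. The result of this section is the following.

**Proposition 3.1.** *There are $K_0$ and a closed set $Z$ with $m(Z)=0$ such that, for every neighborhood $O$ of $Z$ and all small $r$, the following holds. If $z$ is $(r,K_0)$-flat, then $f^iz\in O$ for at least $\frac1{10}\log\frac1r$ integers $i$ with $|i|\le\log\frac1r$.*

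We first approximate $E^{su}$ near a flat point. In the chart at $z$, let $\alpha$ be the $1$-form with kernel $E^{su}$ and $\alpha(\partial_t)=1$.

**Lemma 3.2.** *If $z$ is $(r,k+2)$-flat and $r$ is small, there is a closed $1$-form $\beta$ with $|\beta-\alpha|\lesssim r^{\theta k}$ on $W^u_r(z)\cup W^s_r(z)$. Each of its $C^\ell$ norms is $O(r^{-2k})$, and its second derivatives on $B(z,r)$ are $O(r^{-2})$.*

*Proof.* Rescale the chart by $1/r$ and put $\epsilon=r^\theta$. The leaves $S(p)$ and $U(q)$ become graphs whose $i$-th derivatives are $O(\epsilon^i)$, for $i\ge1$. Their heights are $O(\epsilon)$, and they agree at crossings up to $O(\epsilon^{k+1})$.

In the balls of radius $1/2$ of $\mathbb R^{d_u}$ and $\mathbb R^{d_s}$, fix increasing finite sets that are unisolvent for polynomials of degree $\le i$, for $0\le i\le k$. The corresponding leaves form the *$i$-th grid*. Its crossings are an $O(\epsilon)$ perturbation of a product set. So a unique polynomial $P_i$, of degree $\le i$ in $u$ and $\le i$ in $s$, interpolates the unstable heights at these crossings. Put $P_{-1}=0$.

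We claim that $P_i$ equals the height up to $O(\epsilon^{i+1})$ on every leaf of both families. Assume this for smaller indices. For $l\le i$, the polynomial $P_l-P_{l-1}$ is $O(\epsilon^l)$ at the crossings of the $l$-th grid, so its coefficients are $O(\epsilon^l)$. Differentiate it $i+1$ times along a leaf. At least $i+1-l$ derivatives fall on the graph of the leaf, so the result is $O(\epsilon^{i+1})$.

Thus $P_i$ minus the height has $(i+1)$-th derivatives $O(\epsilon^{i+1})$ on every leaf. On a grid leaf it is $O(\epsilon^{i+1})$ at a unisolvent set, hence everywhere. Any other leaf crosses the grid leaves of the opposite family in a unisolvent set. This proves the claim.

The first derivatives of $P_k$ minus the height are then also $O(\epsilon^{k+1})$ along all these leaves. Take $\beta=dt-dP_k$ and undo the scaling. ∎

*Proof of Proposition 3.1.* Let $j=\lceil\frac1{10}\log(R/r)\rceil$, so that $B^u_i(z,R)\subset W^u_r(z)$ for $i\ge j$. Push $\alpha$ and $\beta$ forward as sections of $T^*M$. By bounded distortion, $|\alpha_i|\asymp1/\gamma_i(z)$ on $W^u_R(f^iz)$.

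Fix $k$ so large that $|\beta_i-\alpha_i|\le r/\gamma_i(z)$ there for $j\le i\le3j$, and put $K_0=k+2$. For $i<j$, the norm of $\beta_i$ is at most a fixed power of $1/r$. With $\rho$ and $\ell\ge3$ large, (2.2) gives
$$\|\gamma_i(z)\beta_i\|_{\ell,f^iz}\le C\qquad(2j\le i\le3j).$$

Let $Z^u$ be the closed set of points whose unstable $R$-ball carries a section of $(E^{su})^\perp$ with $C^\ell$ norm at most $C$ and pointwise norm at least $1/C$. By compactness, the points $f^iz$ with $2j\le i\le3j$ approach $Z^u$ as $r\to0$. So we are done if $m(Z^u)=0$. We are also done if the analogous set $Z^s$ is null.

Suppose both sets have positive measure. By ergodicity and (2.2), $E^{su}$ is uniformly $C^3$ along almost every unstable plaque, hence along all of them. The same holds for stable plaques. So
$$\Omega(v,v')=\partial_v\alpha(v')-\partial_{v'}\alpha(v)\qquad(v\in E^u,\ v'\in E^s)$$
defines a continuous invariant tensor with values in $TM/E^{su}$. Let $Z=\{\Omega=0\}$.

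At a flat point, interpolation bounds the derivatives of $\alpha-\beta$ along both leaves by $O(r^{\theta k/2-1})$. Since $d\beta=0$, this also bounds $|\Omega(z)|$. If $k$ was chosen large enough, $|\Omega(f^iz)|\le r$ for $0\le i\le3j$. It remains to show $m(Z)=0$. Otherwise $Z=M$, since $Z$ is closed and invariant.

We claim that $E^{su}$ is Lipschitz. Let $d(y,z)=r$. Applying Lemma 2.1(a) for $f$ and then for $f^{-1}$, we join $y$ by two legs of length $O(r)$ to a point $y'$. This point follows $z$ forwards up to time $N=N(z,r)$, and backwards up to the corresponding time for $f^{-1}$. Let $v\in E^s(y')$ be a unit vector. The component of $Df^iv$ along $E^c\oplus E^u$ in the chart at $f^iz$ is multiplied at each step by at least $\gamma_1(f^iz)$, with error $O(r_i\nu_i(z))$. So at time $0$ it is
$$\lesssim\nu_N(z)/\gamma_N(z)+r\sum_i\nu_i(z)\lesssim r.$$
The same holds for $E^u$, and $E^{su}$ is Lipschitz along the two legs. The claim follows.

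At points of differentiability, $d\alpha$ vanishes on $E^u\times E^u$ and on $E^s\times E^s$, because these bundles are integrable. It vanishes on $E^u\times E^s$ because $\Omega=0$. A Lipschitz distribution that is involutive almost everywhere is uniquely integrable [S]. Every chain of stable and unstable leaves then stays in one integral hypersurface. This contradicts accessibility. ∎

## 4. Functions of the jets of stable leaves

The function $p\mapsto t_z(S(p),U)$ is only Hölder, but it is very close to a smooth function of the jet of $S(p)$. In this section we show that such functions behave like polynomials on most dynamical balls. The main result is Proposition 4.5. Throughout, $K$ and $\kappa$ are fixed positive integers.

### 4.1. The space $\mathcal S$

The $K$-jets at $z$ of functions vanishing on $S(z)$ form a subspace of the space of all $K$-jets. Its top exterior power is a line $\mathbb L_1(z)$ in a smooth vector bundle $\mathbb V_1$, to which $f$ lifts. This line field is invariant. By interpolation it is Hölder, with some exponent $\theta_1\le1/10$.

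Fix an integer $D\ge(K+2)/\theta_1$. Let $\mathcal S$ be the space of real functions $z\mapsto\Psi(\mathbb L_1(z))$ with $\Psi\in C^{D+1}(\mathbb P\mathbb V_1)$, with the quotient norm. Put $\mathbb V=\mathbb V_1^{\otimes D}$ and $\mathbb L=\mathbb L_1^{\otimes D}$.

**Lemma 4.1.** *If $U$ passes within $\rho$ of $z$, there is $g\in\mathcal S$ with $\|g\|\lesssim1$ such that $t_z(S(p),U)=g(p)+O(\rho^{K+1})$ for $p\in B(z,\rho)$.*

*Proof.* Replacing $S(p)$ by the graph of its Taylor polynomial of degree $K$ at $p$ changes $t_z$ by $O(\rho^{K+1})$. The Taylor coefficients are smooth functions of $\mathbb L_1(p)$. By the implicit function theorem, the new value of $t_z$ is a uniformly smooth function of $p$ and these coefficients. Extend it using a cutoff. ∎

When estimating a single section, we multiply the lift of $f$ by a constant so that it does not increase norms. We write $J^k\sigma$ for the $k$-jet along the leaf.

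**Lemma 4.2.** *For every $\rho\ge1$ there is $k$ with the following property for all $\ell>k$. Suppose $j$ is large and*
$$\|\sigma\|_{\ell,z}\lesssim e^{\rho j}\|\sigma_j\|_{0,f^jz},\qquad\|\sigma_i\|_{0,f^iz}\lesssim e^{\rho(j-i)}\|\sigma_j\|_{0,f^jz}\quad(i\le j).$$
*Then $\|\sigma_j\|_{\ell,f^jz}\lesssim|J^k\sigma_j(p)|$ for every $p\in W^u_R(f^jz)$.*

*Proof.* Normalize $\|\sigma_j\|_{0,f^jz}=1$ and take $k$ large. By (2.2) with rate $\rho+1$, we have $\|\sigma_i\|_{\ell,f^iz}\lesssim e^{\rho(j-i)}$ for all $i\le j$. Taylor's formula for $\sigma_{j-l}$ at $f^{-l}p$ gives
$$1\le C_l|J^k\sigma_j(p)|+Ce^{\rho l}(2Re^{-10l})^{k+1}.$$
Fix $l$ so that the last term is less than $1/2$. ∎

We obtain such times from Pliss's lemma. If $u_0\le\dots\le u_J$, call $j$ a *$\rho$-Pliss time* when $u_j-u_i\le\rho(j-i)$ for all $i<j$. At most $(u_J-u_0)/\rho$ times are not $\rho$-Pliss.

### 4.2. The minimal sub-bundle

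The coordinates of $\mathbb L$ may satisfy linear relations with smooth coefficients along the leaves. We remove them as follows.

Fix a large $\ell$. Let $\mathsf r(z)$ be the least rank of a $C^\ell$ sub-bundle of $\mathbb V$ that contains $\mathbb L$ over some neighborhood of $z$ in its unstable leaf. This function is invariant, so it equals a constant $\mathsf r$ almost everywhere.

Call a section $w$ of $\bigwedge^{\mathsf r}\mathbb V$ over $W^u_R(z)$ *admissible* if it is $C^\ell$, decomposable and nowhere zero, and its sub-bundle $\mathbb W$ contains $\mathbb L$. By Poincaré recurrence, such a section exists for almost every $z$. Put
$$T(w,z)=\|w\|_{\ell,z}\big/\inf\nolimits_{W^u_R(z)}|w| .$$
By Section 2.3, with $C_0\ge1$ independent of $\ell$,
$$T(w_j,f^jz)\le C_\ell e^{C_0j}T(w,z).\tag{4.1}$$

**Lemma 4.3.** *For every $\varepsilon>0$ and every large $\ell$ there are $T_0,C,c$ with the following property. Let $T(w,z)\le e^s$ and $t\ge1$. For all $x\in W^u_{R/2}(z)$ outside a set of leaf volume $Ce^{-ct}$,*
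$$\#\{1\le i\le t:T(w_i,f^ix)>T_0\}\le\varepsilon(t+s)+C.$$

*Proof.* Start at $fx$. Let $u_i=-\log\|w_i\|_{0,f^ix}$, using the $C^\ell$ norm for the initial term. The total increase is at most $C_0t+s+C$. Take $\rho=4C_0/\varepsilon$. Then all but $\varepsilon(t+s)/4+C$ times are Pliss times to which Lemma 4.2 applies.

Call a cube of depth $i$ *fair* if the conclusion of Lemma 4.2 holds for $w_i$ on the ball of radius $R/2$ about its center. The cube of $x$ is fair at each of the above times. On fair cubes, the normalized sections $w_i$ lie in a compact family of sections with nowhere vanishing $k$-jet. The zero set of such a section lies in countably many hypersurfaces, so it is null.

By compactness there is $\epsilon>0$ such that the $\epsilon$-neighborhood of $\{|w_i|\le\epsilon\}$ occupies at most a fraction $\varepsilon/4$ of any fair cube. Fix $l$ with $2Re^{-10l}<\epsilon$. Conditionally on a fair cube of depth $i$, we get $T(w_{i+l},f^{i+l}x)\le T_0$ outside an event of probability at most $\varepsilon/4$ that is a union of cubes of depth $i+l$. Apply the Azuma–Hoeffding inequality in each residue class modulo $l$. ∎

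**Lemma 4.4.** *For large $\ell$, the function $T(z)=\inf_wT(w,z)$ satisfies $m\{T\ge e^s\}\lesssim e^{-cs}$.*

*Proof.* Apply Lemma 4.3 with $\varepsilon=1/(8C_0)$ and $t=s$ on each plaque containing a point with $T<e^s$. By (4.1), $T(f^sx)\le Ce^{s/4}$ outside a set of leaf volume $Ce^{-cs}$. By invariance, for large $s$,
$$m\{T\ge e^{s/2}\}\le m\{T\ge e^s\}+Ce^{-cs}.$$
Sum over $s,2s,4s,\dots$, using that $T<\infty$ almost everywhere. ∎

### 4.3. Regular depths

**Proposition 4.5.** *For every $\varepsilon>0$ there are $\varepsilon'>0$ and $\Lambda^*$ with the following property. For every large $\ell$ and every $T_1$, there is a closed set $\mathcal N$ with $m(\mathcal N)=0$ such that the following holds for each neighborhood $O$ of $\mathcal N$ and all large $n$.*

*Let $w$ be admissible over $W^u_R(z)$. Suppose that $T(w_j,f^jz)\le T_1$ and $f^jz\notin O$ for all but $\varepsilon'n$ integers $j\in[0,\kappa n]$. Then there is $\Lambda\in[1,\Lambda^*]$ such that all but $\varepsilon n/\Lambda$ integers in $[n/2,\kappa n]$ are "regular", in the following sense.*

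*If $i\le j$ are regular, $g\in\mathcal S$ has norm at most $1$, $p,p'\in B^u_i(z,R)$, and $A$ is a cube of depth $j$ containing $z$, then*
$$|g(p)-g(p')|\lesssim e^{\Lambda(j-i)}\big(\operatorname{osc}_Ag+e^{-Kn}\big)\,d(f^ip,f^ip')^{\theta_1}+e^{-Kn}.\tag{4.2}$$

For $i=j$ this gives equicontinuity relative to the oscillation. For $i<j$ it says that the oscillation cannot drop too fast.

*Proof.* **Step 1: reduction to finite dimension.** Move $z$ to the first time at which $T\le T_1$. For small $\varepsilon'$, this shifts depths by less than $n/4$ and multiplies norms in $\mathcal S$ by at most $e^n$. So we may assume $T(w,z)\le T_1$, provided that we treat depths $\ge n/4$ and functions of norm $O(e^n)$.

Normalize $\inf|w|=1$ and write $w=e_1\wedge\dots\wedge e_{\mathsf r}$, with a frame of bounded $C^\ell$ norm. Near $z$, trivialize $\mathbb V_1$ and take the section of $\mathbb L_1$ with a suitable coordinate equal to $1$. Write its $D$-th tensor power as $v=\sum v_ae_a$.

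By Taylor's formula for $\Psi$, on $B^u_{n/4}(z,R)$ the function $g$ is within $O(e^{-(K+1)n})$ of a linear form in $v(p)$ whose coefficients are polynomial in $p$. Express this form in the frame and expand again. With the same error, $g$ equals $\sum P_av_a$, where the $P_a$ are polynomials of degree $\le D$ on the leaf.

Let $\mathcal C$ be the space of sections
$$\sigma=\sum_aP_a\,e_1\wedge\dots\widehat{e_a}\dots\wedge e_{\mathsf r},\qquad\deg P_a\le D.$$
Define $g_\sigma$ by $v\wedge\sigma=g_\sigma w$. These are exactly the functions $\sum P_av_a$. The dimension of $\mathcal C$ is bounded independently of $\varepsilon$ and $\ell$.

**Step 2: the regular depths.** Let $u_0$ be the logarithm of the volume of the unit ball of $\|\sigma\|_{\ell,z}$ in $\mathcal C$. For $j\ge1$, define $u_j$ in the same way from the norm $\|\sigma_j\|_{0,f^jz}$. These norms decrease with $j$. By convexity, the ratio between the norms of a vector at times $i<j$ is at most $e^{u_j-u_i}\dim\mathcal C$.

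The set $B^u_j(z,R)$ contains a ball of exponentially small radius, and the $P_a$ have bounded degree. Hence $u_j-u_0\le C_2j+C$, with $C_2$ independent of $\varepsilon$ and $\ell$.

Let $l$ be a large integer, fixed below, and put $b_j=(u_{j+l}-u_j)/l$. For large $n$,
$$\sum_{a=1}^{a_*}2^a\,\#\{j\le\kappa n:b_j\ge2^a\}\le2\sum_{j\le\kappa n}b_j\le4C_2\kappa n .$$
So for some $Q=2^a\le2^{a_*}$, at most $4C_2\kappa n/(a_*Q)$ times have $b_j\ge Q$. Put $\Lambda=C_3Q$, where $C_3$ is the constant of Step 4, which is independent of $\varepsilon$ and $\ell$.

Call $j$ *regular* if it is $\rho$-Pliss for $(u_i)$, $b_j<Q$, $T(w_j,f^jz)\le T_1$ and $f^jz\notin O$. Choose $a_*$ large, then $\rho$ large and $\varepsilon'$ small, all in terms of $\varepsilon$ only. Then at most $\varepsilon n/\Lambda$ depths are irregular. Take $\ell$ larger than $2^{a_*}$, $D$ and the integer $k$ of Lemma 4.2.

At a regular depth, Lemma 4.2 applies to every $\sigma\in\mathcal C$. Normalize $\|\sigma_j\|_{0,f^jz}=1$. Since $b_j<Q$, Taylor's formula gives
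$$e^{-Ql}/\dim\mathcal C\le\|\sigma_{j+l}\|_{0,f^{j+l}z}\le C|J^Q\sigma_j(f^jz)|+C(Re^{-10l})^{Q+1}.$$
The constant $C$ does not depend on $l$. Fixing $l$ large, we conclude that
$$\|\sigma_j\|_{\ell,f^jz}\asymp\|\sigma_j\|_{0,f^jz}\asymp|J^Q\sigma_j(f^jz)|.\tag{4.3}$$

**Step 3: absence of further relations.** After normalization, the pairs $(w_j,\sigma_j)$ at regular depths lie in a compact family of pairs $(w',\sigma')$ over balls $W^u_R(z')$. In this family, $w'$ is admissible with $T\le T_1$, and $\sigma'$ is a section of $\bigwedge^{\mathsf r-1}\mathbb W'$ with bounded $C^\ell$ norm and $k$-jet bounded below. The family does not depend on $O$.

Let $\mathcal N$ be the set of $z'$ carrying such a pair with $\mathbb L\wedge\sigma'=0$ on some ball of radius $1/10$ in $W^u_5(z')$. This set is closed. On an open subset of that ball, $\sigma'$ is non-zero. It is then decomposable, and defines a $C^\ell$ sub-bundle of rank $\mathsf r-1$ containing $\mathbb L$. By the definition of $\mathsf r$ and absolute continuity, $m(\mathcal N)=0$.

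For $z'\notin O$, compactness gives a uniform lower bound for $\sup|\mathbb L\wedge\sigma'|$ on every such ball.

**Step 4: conclusion.** Put
$$\Gamma_j=\frac{|v_j|\,|J^Q\sigma_j|}{|w_j|}(f^jz),$$
now with the unscaled lifts, so that $v_j\wedge\sigma_j=(g_\sigma\circ f^{-j})\,w_j$. By bounded distortion, $v_j/|v_j(f^jz)|$ is uniformly Hölder on $W^u_R(f^jz)$.

At a regular depth $i$, (4.3) and the bound on $T$ show that $g_\sigma\circ f^{-i}$ has $\theta_1$-Hölder norm $O(\Gamma_i)$ on $W^u_R(f^iz)$. At a regular depth $j$, Step 3 gives $\Gamma_j\lesssim\sup_A|g_\sigma|$.

Finally, the action of $f$ on $Q$-jets is block triangular. Its diagonal blocks and their inverses have norm at most $e^{C(Q+1)}$, with $C$ depending only on $f$ and $\mathbb V$. Hence $\Gamma_i\lesssim e^{C_3Q(j-i)}\Gamma_j$. Apply these three bounds to the approximation of $g-g(z)$ from Step 1. ∎

## 5. Cancellation in a cell

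From now on $\lambda^c=0$. In this section we define a set of good points, attach a cell to each of them, and estimate an oscillatory integral over the cell.

### 5.1. Good points

Choose $C_1\ge10$ so that, for $r=e^{-C_1n}$ and all $z$,
$$W^u_r(f^nz)\subset f^nB^u_{2n}(z,10),\qquad W^s_r(f^nz)\subset f^nW^s_{10}(z).$$
Fix integers $L\ge C_1K_0+10$ and $\kappa\ge10L/\theta$, and put $K=2L+2\kappa$ and $\delta=\theta^2/2$. Given a large frequency $b$, define
$$n=\lfloor(\log b)/L\rfloor,\qquad N=2\kappa n,\qquad\lambda=e^{\delta n}/b .$$
Cubes of depth $N$ are called *final*.

Section 4 gives spaces $\mathcal S$ for $f$ and $\mathcal S'$ for $f^{-1}$, with a common exponent $\theta_1$. We make the following choices, in order.

1. Apply Proposition 4.5 to $f^{-1}$ with $\varepsilon_s=\delta/32$, obtaining $\Lambda_s^*$. Apply it to $f$ with $\varepsilon_u=\theta_1\delta/(128\Lambda_s^*)$.
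2. Take $\varepsilon_0>0$ much smaller than $\delta$ and than both numbers $\varepsilon'$. Put $\varepsilon_1=\varepsilon_0/(1000\kappa)$.
3. Fix $\ell$ large, and let $T_0$ be given by Lemma 4.3 for $\varepsilon_1$. Take $T_1$ to be a large multiple of $T_0$. This determines null sets $\mathcal N^u$ and $\mathcal N^s$.
4. Since $\lambda^c=0$, for large $n_0$ the closed set $\{|\log\gamma_{n_0}|\ge\delta n_0/(8\kappa)\}$ has measure less than $\varepsilon_1$. Choose a Lipschitz $h\ge0$ with $\int h\,dm<\varepsilon_1$ such that $h\ge1$ near this set and near $Z\cup\mathcal N^u\cup\mathcal N^s$.

Call $z$ *forward controlled* if $\sum_{0\le i\le N}h(f^iz)\le2\varepsilon_0n$. Averaging over blocks of length $n_0$ shows that such a point satisfies, for large $n$,
$$|\log\gamma_i(z)|\le\delta n\qquad(0\le i\le N).\tag{5.1}$$
*Backward controlled* points are defined symmetrically.

**Definition 5.1.** A point $z$ belongs to $\mathcal G_n$ if there are admissible sections $w^u$ over $W^u_R(f^{-N}z)$ and $w^s$ over $W^s_R(f^Nz)$ such that $\sum_{|i|\le N}\phi_i\le\varepsilon_0n$. Here $\phi_i$ is $h(f^iz)$ plus the number of these two sections whose image at $f^iz$ has $T>T_0$.

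**Lemma 5.2.** *(a) $m(M\setminus\mathcal G_n)\lesssim e^{-cn}$.*

*(b) Outside a set of volume $O(e^{-ct})$, every $z$ has a time $i\in[t,2t]$ such that $f^iz\in\mathcal G_n$ for all $n<t/(2\kappa)$.*

*Proof.* Use Proposition 2.3, Lemma 4.4, and Lemma 4.3 with $s=t$ on each plaque. Outside a set of volume $O(e^{-ct})$, they give sections with $\sum_{0<i<3t}\phi_i\le15\varepsilon_1t$. Taking $t=N$ proves (a), by invariance of $m$.

By the maximal inequality on $\mathbb Z$, there is $i\in[t,2t]$ at which all centered averages of $\phi$ over intervals in $(0,3t)$ are at most $50\varepsilon_1$. This proves (b). ∎

### 5.2. Cells

Let $z_0\in\mathcal G_n$. For $x\in B^u_{2n}(z_0,10)$ and $y\in W^s_{10}(z_0)$, define the *temporal distance*
$$\Delta(x,y)=\gamma_n(z_0)^{-1}\,t_{f^nz_0}\big(S(f^nx),U(f^ny)\big).$$
It vanishes if $x=z_0$ or $y=z_0$. Let $j_0=j_0(z_0)$ be the least $j\ge2n$ such that
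$$|\Delta|\le\lambda\quad\text{on }B^u_j(z_0,10)\times W^s_{10}(z_0).$$
This product, for $j=j_0$, is the *cell* of $z_0$.

The point $f^nz_0$ is not $(e^{-C_1n},K_0)$-flat. Otherwise Proposition 3.1 would give $n$ times in $[-N,N]$ with $h\ge1$. By (5.1) and the choice of $L$, it follows that $j_0>2n$.

Hölder continuity of the leaves and the choice of $\kappa$ show that $\Delta$ varies by at most $b^{-3}$ when $x$ or $y$ moves in a dynamical ball of radius $10$ and depth at least $\kappa n/2$. In particular $j_0\le\kappa n/2+1$.

**Proposition 5.3.** *Let $A\subset B^u_{j_0}(z_0,10)$ be a cube of depth $j_0$, and $B\subset W^s_{10}(z_0)$ a cube of depth $0$. Let $F$ be supported on final cubes in $A$ that contain a forward controlled point. Let $G$ be supported on final cubes in $B$ that contain a backward controlled point. If $be^{-\delta n/4}\le|\xi|\le be^{\delta n/4}$, then*
$$\Big|\int_A\!\int_Be^{i\xi\Delta(x,y)}F(x)G(y)\,dy\,dx\Big|\lesssim e^{-cn}(\operatorname{vol}A\cdot\operatorname{vol}B)^{1/2}\|F\|_{L^2}\|G\|_{L^2}.$$

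The proof occupies the rest of this section. The kernel has modulus one. By interpolation, it is enough to bound the integral by $Ce^{-cn}\operatorname{vol}A\cdot\operatorname{vol}B$ when $|F|,|G|\le1$.

Call $x\in A$ *typical* if Proposition 4.5 applies at $f^nx$. Call $y\in B$ *typical* if it applies to $f^{-1}$ at $f^ny$. In both cases the neighborhood $O$ is $\{h\ge1\}$.

For $i\le j_0$, the ball $W^u_R(f^ix)$ lies in $fW^u_R(f^{i-1}z_0)$. So the section $w^u$ of $z_0$ has $T\le T_1$ at $f^ix$ for all but $\varepsilon_0n+1$ of these times. By (4.1), it has $T\le e^n$ at time $j_0$, and Lemma 4.3 controls the later times. Hence all points in the support of $F$ are typical, apart from a fraction $O(e^{-cn})$ of $A$. The same argument applies to $G$.

We may therefore assume that $F$ and $G$ are supported on final cubes containing typical points.

### 5.3. Corners

Write $A_j(x)$ and $B_i(y)$ for the cubes containing $x$ and $y$. For sets $X$ and $Y$, put
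$$\mathcal D(X,Y)=|\xi|\sup|\Delta(x,y)-\Delta(x',y)-\Delta(x,y')+\Delta(x',y')|,$$
where $x,x'\in X$ and $y,y'\in Y$.

Fix typical $x$ and $y$, and write $\mathcal D(j,i)=\mathcal D(A_j(x),B_i(y))$. Call $j$ a *regular column* if $j-n$ is regular for $f^nx$. Call $i$ a *regular row* if $i+n$ is regular for $f^ny$. Let $\Lambda_u$ and $\Lambda_s$ be the corresponding constants.

By Lemma 4.1, inequality (4.2) applies to $\xi\Delta$ in each variable, with $O(e^{-2n})$ in place of $e^{-Kn}$.

**Lemma 5.4.** *There are $c_1,c_2>0$ such that at least $c_2n$ regular columns $j\in[j_0,\kappa n]$ admit a regular row $i\in[0,n]$ with $c_1\le\mathcal D(j,i)\le1$.*

*Proof.* Let $j_1$ be the first regular column $\ge j_0$. Let $I$ be the set of regular rows in $[0,\delta n/(8\Lambda_s)]$. For large $n$, $\#I\ge\delta n/(16\Lambda_s^*)$.

By minimality of $j_0$,
$$\mathcal D\big(B^u_{j_0-1}(z_0,10),W^s_{10}(z_0)\big)\ge|\xi|\lambda\ge e^{3\delta n/4}.$$
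Apply (4.2) from the last regular column below $j_0$ to $j_1$, and then from the last regular row $\le0$ to $i\in I$. The total loss is $O(e^{(\varepsilon_u+\varepsilon_s+\delta/8)n})$. So $\mathcal D(j_1,i)>1$ for every $i\in I$.

Let $j(i)$ be the first regular column after $j_1$ with $\mathcal D(j(i),i)\le1$. It is at most $\kappa n$. For a regular column $j$, let $\operatorname{gap}(j)$ be its distance to the preceding regular column. Then $\Lambda_u\operatorname{gap}(j)\le\varepsilon_un+C$, so the noise $e^{-2n}$ is negligible in the following estimates. By (4.2),
$$\mathcal D(j(i),i)\gtrsim e^{-\Lambda_u\operatorname{gap}(j(i))}.$$

If $i<i'$ and $j(i)=j(i')=j$, then (4.2) in the second variable gives
$$\mathcal D(j,i')\lesssim e^{-\theta_1(i'-i)}+e^{-2n}.$$
So a column $j$ is used by at most $(\Lambda_u\operatorname{gap}(j)+C)/\theta_1$ rows.

A gap of length $g$ contains $g-1$ irregular columns. For a large constant $g_0$, the columns with gap at least $g_0$ are therefore used by at most
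$$4\varepsilon_un/\theta_1=\delta n/(32\Lambda_s^*)$$
rows in total. For the other rows, $\mathcal D(j(i),i)$ is bounded below, and each column is used boundedly often. ∎

### 5.4. The gain at a corner

Regard elements of $\mathcal S'$ as functions of $y$ by composing with $f^n$. By Lemma 4.1, for each $x\in A$ there is $g_x\in\mathcal S'$ with
$$|\xi\Delta(x,\cdot)-g_x|\le e^{-2n},\qquad\|g_x\|\le e^{(L+2)n}.$$

For a cube $Y\subset B$ of depth $i$ and $g\in\mathcal S'$, define
$$|g|_Y=\operatorname{osc}_Yg+e^{-2Ln-i}\|g\|,$$
$$\Phi_Y(g)=\frac1{\operatorname{vol}Y}\int_Ye^{ig}G,\qquad\Phi^*_Y(g)=\sup_{g'\in\mathcal S'}\frac{|\Phi_Y(g')|}{1+|g'-g|_Y}.$$

Let $Y'$ run over the descendants of $Y$ in a given generation, and let $p_{Y'}$ be their relative volumes. Since $|\cdot|_{Y'}\le|\cdot|_Y$,
$$\Phi_Y^*(g)^2\le\sum p_{Y'}\Phi^*_{Y'}(g)^2.\tag{5.2}$$
Also $\Phi^*_Y(g+u)\le(1+|u|_Y)\Phi^*_Y(g)$.

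For $y\in Y$ and $|u|_Y\le2$ we have
$$|e^{-iu(y)}\Phi_Y(g+u)-\Phi_Y(g)|\lesssim|u|_Y\,\Phi_Y^*(g),\tag{5.3}$$
with an absolute constant. Indeed, $s\mapsto e^{-isu(y)}\Phi_Y(g+su)$ has spectrum in $[-|u|_Y,|u|_Y]$ and is bounded by $(1+|s||u|_Y)\Phi_Y^*(g)$. So (5.3) is Bernstein's inequality.

Fix $\epsilon_1>0$ much smaller than $c_1$. By (4.2) and the choice of $K$, there is $l_1$ such that, if $Y=B_i(y)$ for a regular row $i\in[0,n]$ of a typical $y$, then
$$|\cdot|_{Y'}\le\epsilon_1|\cdot|_Y\quad\text{for all descendants }Y'\text{ that are }l_1\text{ generations below }Y.\tag{5.4}$$

**Lemma 5.5.** *There is $\delta_1>0$ with the following property. Suppose that $Y$ satisfies (5.4), and that $u=g_2-g_1$ has $\operatorname{osc}_Yu\ge c_1/2$ and $|u|_Y\le2$. Then, for $g=g_1$ or $g=g_2$,*
$$\Phi_Y^*(g)^2\le(1-2\delta_1)\sum p_{Y'}\Phi^*_{Y'}(g)^2 .$$

*Proof.* Suppose the inequality fails at $g$, so that $\Phi^*_Y(g)>0$. Choose $g'$ with
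$$|\Phi_Y(g')|\ge(1-\delta_1)(1+\tau)\Phi^*_Y(g),\qquad\tau=|g'-g|_Y.$$
By (5.4),
$$|\Phi_Y(g')|\le(1+\tau/2)\sum p_{Y'}\Phi_{Y'}^*(g)\le(1+\tau/2)(1+O(\delta_1))\,\Phi^*_Y(g).$$
So $\tau=O(\delta_1)$. By (5.3), $|\Phi_Y(g)|\ge(1-O(\delta_1))\Phi^*_Y(g)$. Therefore
$$\sum p_{Y'}\Phi^*_{Y'}(g)^2\le(1+O(\delta_1))\Big|\sum p_{Y'}\Phi_{Y'}(g)\Big|^2 .$$
The $p_{Y'}$ are bounded below. So, as $\delta_1\to0$, every $Y'$ satisfies
$$\Phi_{Y'}(g)=(1+o(1))\Phi_Y(g),\qquad\Phi^*_{Y'}(g)\le2|\Phi_Y(g)|.$$

Suppose this holds for both $g_1$ and $g_2$. Applying (5.3) on each $Y'$ gives
$$(1+o(1))\,\Phi_Y(g_2)/\Phi_Y(g_1)=e^{iu(y)}+O(\epsilon_1)+o(1)\qquad\text{for all }y\in Y.$$
This contradicts $c_1/2\le\operatorname{osc}_Yu\le2$. ∎

*Proof of Proposition 5.3.* Fix $\epsilon_2$ much smaller than $\delta_1$ and $c_1$. Call a pair of cubes $(X,Y)$ a *corner* if:

- $c_1\le\mathcal D(X,Y)\le1$;
- $Y$ satisfies (5.4);
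- $\mathcal D(X',Y)\le\epsilon_2$ for all descendants $X'$ that are $l_2$ generations below $X$.

By (4.2), we can fix $l_2$ so that all the pairs from Lemma 5.4 are corners.

At a corner, choose $x_1,x_2\in X$ that nearly attain $\mathcal D(X,Y)$, and apply Lemma 5.5 to $g_{x_1}$ and $g_{x_2}$. We obtain a descendant $X'$, which is $l_2$ generations below $X$, such that
$$\Phi^*_Y(g_x)^2\le(1-\delta_1)\sum p_{Y'}\Phi^*_{Y'}(g_x)^2\qquad\text{for all }x\in X'.\tag{5.5}$$

Fix $y$. Descend along the cubes of $x$. Whenever a cube $X$ forms a corner with some $B_i(y)$, select it together with the first such $i$, and skip $l_2$ generations. Call the selection a *success* if $x\in X'$. Its conditional probability is at least a constant $p>0$. Different selections use different rows, because $\epsilon_2<c_1$.

Let $s(x,y)$ be the number of successes and $s'(x,y)$ the number of selections. Put $1-\delta_2=(1-\delta_1)^{1/l_1}$. By successive conditioning, the average over $x\in A$ of
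$$(1-\delta_2)^{s}(1-p\delta_2)^{-s'}$$
is at most $1$. On the supports of $F$ and $G$, Lemma 5.4 gives $s'\ge c_2n/l_2$.

Now fix $x$ and descend along the cubes in $B$. Use (5.5) whenever it holds, jumping $l_1$ generations, and use (5.2) otherwise. Each jump passes at most $l_1$ rows. On a final cube, $\Phi^*\le\sup|G|$. Hence
$$|\Phi_B(g_x)|^2\le\frac1{\operatorname{vol}B}\int_{\operatorname{supp}G}(1-\delta_2)^{s(x,y)}\,dy .$$
Integrating over the support of $F$ bounds the mean of $|F(x)\Phi_B(g_x)|^2$ by $(1-p\delta_2)^{c_2n/l_2}$. The Cauchy–Schwarz inequality finishes the proof. ∎

## 6. Proof of Theorem B

Call a plaque of $\mathbb B$ *good* if it meets $\mathcal G_n$. The points of a good stable plaque are forward controlled, and those of a good unstable plaque are backward controlled. We prove the following $L^2$ estimate, which will be needed again in Section 7.

**Proposition 6.1.** *There is $\eta>0$ such that, if $F$ and $G$ are supported on good plaques, then $|\mathcal E_b(F,G)|\lesssim b^{-\eta}\|F\|_{L^2}\|G\|_{L^2}$.*

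Theorem B follows at once. By Lemma 5.2(a), the other plaques have measure $O(e^{-cn})$, and $\mathcal E_b$ is uniformly bounded on $L^2\times L^2$ and on $L^1\times L^\infty$.

### 6.1. Linearization along the center

Fix $z_0\in\mathcal G_n\cap\mathbb B$. For a good stable plaque $S$ passing within $e^{-10\theta n}$ of $z_0$, put $\tau(S)=t(S,U(z_0))$. By (5.1) and Lemma 2.1(a) with $r=\lambda+|\tau(S)|$, there is $x(S)\in U(z_0)$ that follows a point of $S$ up to time $N$.

Similarly, for a good unstable plaque $U$ passing within $e^{-10\theta n}$ of $S(z_0)$, put $\tau'(U)=t(S(z_0),U)$. Choose $y(U)\in S(z_0)$ that follows a point of $U$ backwards for $N$ steps.

In these applications of Lemma 2.1 we may take $\epsilon=e^{-2\delta n}$. The point $x(S)$ is forward controlled, and $y(U)$ is backward controlled. Put $\omega(y)=\gamma_n(z_0)/\gamma_n(y)$. This function is uniformly Hölder on $S(z_0)$, and bounded above and below.

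**Lemma 6.2.** *If $x=x(S)\in B^u_{j_0}(z_0,10)$ and $y=y(U)$, then*
$$t(S,U)=\omega(y)\big(\Delta(x,y)+\tau(S)\big)+\tau'(U)+O\big(e^{-2\delta n}(\lambda+|\tau(S)|+|\tau'(U)|)\big).$$

*Proof.* The leaves $S(f^nx)$ and $U(f^ny)$ are at distance $O(\lambda\gamma_n(z_0))$, at points within $O(e^{-10n})$ of $f^nz_0$. Pull such a pair back using Lemma 2.1(a),(b) and (2.1). We obtain $z'\in S(x)$ and $y'\in U(y)$ at distance $O(\lambda)$, whose orbits stay within $O(e^{-10n})$ of that of $y$ up to time $n$, and
$$a(z',y')=\omega(y)\Delta(x,y)+O(e^{-2\delta n}\lambda).$$

By Lemma 2.1(c), $S$ has a point near $z'$ with displacement $-\tau(S)\gamma_N(x)/\gamma_N(z')$ from $z'$. Likewise $U$ has a point near $y'$ with displacement $\tau'(U)\gamma_{-N}(y)/\gamma_{-N}(y')$ from $y'$. Both hold up to the stated error. By bounded distortion, the two ratios equal $\omega(y)$ and $1$, up to $O(e^{-2\delta n})$. Add the three displacements, using (2.1). ∎

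**Lemma 6.3.** *Let $A'\subset B^u_{j_0}(z_0,10)$ be a final cube, and let $I$ be an interval of length $1/b$ within $O(\lambda)$ of $0$. Then*
$$\hat m\{S:x(S)\in A',\ \tau(S)\in I\}\lesssim\operatorname{vol}(A')/b .$$
*The same holds for $y(U)$ and $\tau'(U)$.*

*Proof.* Fix $x_0\in A'$. The diameter of $A'$ is less than $\lambda^2$. Let $Y$ be the set of points on these plaques within $C\lambda$ of $x_0$. Then $m(Y)$ is at least $c\lambda^{d_s}$ times the measure to be estimated.

By (2.1), in the chart at $x_0$ the unstable plaques meeting $Y$ cross $\{u=0\}$ in a set of area $O(\lambda^{d_s}(b^{-1}+\lambda^{1+\theta}))=O(\lambda^{d_s}/b)$. The orbits of points of $Y$ stay near that of $x_0$ up to time $N$. By bounded distortion, $Y$ therefore has leaf volume $\lesssim1/J^u_N(x_0)\asymp\operatorname{vol}A'$ in each of these plaques. ∎

### 6.2. Tiles

For a constant $C_4$ fixed below, the *tile* of $z_0$ is the set of good stable plaques with
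$$x(S)\in B^u_{j_0}(z_0,2),\qquad|\tau(S)|\le C_4\lambda .$$

For each $j$, choose points $z_0\in\mathcal G_n\cap\mathbb B$ with $j_0(z_0)=j$ successively, so that $S(z_0)$ is not in the tile of any point chosen earlier for the same $j$. The process stops, since the chosen points are uniformly separated for fixed $n$. All the chosen tiles together cover the good stable plaques. Assign each good stable plaque to one tile containing it.

Let $\mathcal U(z_0)$ be the set of good unstable plaques within $C/b$ of some plaque of the tile, where $C$ is large in terms of the support of $\zeta$. By Hölder continuity, these plaques pass within $O(e^{-20\theta n})$ of $S(z_0)$. Lemma 6.2 then gives $|\tau'(U)|\lesssim\lambda$. Put $V(z_0)=\operatorname{vol}B^u_{j_0}(z_0,10)$.

**Lemma 6.4.** *For every $U$, the sum of $V(z_0)$ over the chosen points with $U\in\mathcal U(z_0)$ is $O(n)$.*

*Proof.* There are $O(n)$ values of $j_0$, so fix one of them. Divide the points into $O(1)$ classes in which $t(S(z_0),U)$ varies by at most $\lambda$. For each $z_0$, let $x'(z_0)\in U$ follow a point of $S(z_0)$ up to time $N$. By bounded distortion,
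$$V(z_0)\asymp\operatorname{vol}B^u_{j_0}(x'(z_0),1/2).$$
It suffices to show that these balls are disjoint within a class.

Suppose the balls of $z_0$ and of a later point $z_1$ meet. Then $S_1=S(z_1)$ passes within $O(e^{-20\theta n})$ of $z_0$. In the cell of $z_0$ we have $x(S_1)\in B^u_{j_0}(z_0,2)$. This is because, at time $j_0$, the points $x(S_1)$ and $z_0$ are within $o(1)$ of $x'(z_1)$ and $x'(z_0)$ respectively, and all four orbits stay close until then.

Since $|t(S_1,U)-\tau'(U)|\le\lambda$ and $|\Delta|\le\lambda$, Lemma 6.2 gives $|\tau(S_1)|\le C\lambda$. For large $n$, this constant depends only on the bounds for $\omega$. Take $C_4$ larger than it. Then $S_1$ lies in the tile of $z_0$, a contradiction. ∎

### 6.3. Proof of Proposition 6.1

Disintegrating $m$, write
$$\mathcal E_b(F,G)=\iint F(S)G(U)\,\mathcal K(S,U)\,d\hat m(S)\,d\hat m(U).$$
The kernel vanishes unless $S$ and $U$ are within $O(1/b)$ of each other. Near a closest point $p$, replace the plaques by planes parallel to $E^s(p)$ and $E^u(p)$, and freeze the densities and cutoffs. This gives
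$$\mathcal K(S,U)=b\,k_p\big(b\,t(S,U)\big)+O(b^{1-\theta}).$$
Here $k_p$ is a bounded multiple of the Radon transform of $\zeta$ along $E^{su}(p)$, possibly reflected. It is smooth and compactly supported, has integral zero, and is Hölder in $p$.

For each plaque, the plaques of the other family within $O(1/b)$ of it have measure $O(1/b)$. By Schur's test, errors of size $O(be^{-cn})$ on this support are negligible.

Let $S$ be assigned to the tile of $z_0$, and let $U\in\mathcal U(z_0)$. Let $x$ and $y$ be fixed representatives of the final cubes containing $x(S)$ and $y(U)$. Since $b\lambda e^{-2\delta n}=e^{-\delta n}$, Lemma 6.2 allows us to replace $\mathcal K(S,U)$ by
$$b\,k_y\Big(b\,\omega(y)\big(\Delta(x,y)+\tau(S)+\tau''(U)\big)\Big)=\int\hat k_y(\xi/b)\,e^{i\xi(\Delta(x,y)+\tau(S)+\tau''(U))}\,d\xi .$$
Here $\tau''=\tau'/\omega(y)$, and $\hat k_y$ is a rescaled Fourier transform of $k_y$. It satisfies $|\hat k_y(s)|\lesssim\min\{|s|,|s|^{-3}\}$.

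Define $F_\xi$ on each final cube $A'$ by
$$F_\xi=\frac1{\operatorname{vol}A'}\int_{x(S)\in A'}F(S)e^{i\xi\tau(S)}\,d\hat m,$$
integrating only over the plaques assigned to this tile. Define $G_\xi$ in the same way from $\mathcal U(z_0)$ and $\tau''$.

The weight $\varpi(\xi)=(1+\xi^2/b^2)^{-1}$ has Fourier transform $\pi be^{-b|\tau|}$. By Lemma 6.3 and Schur's test,
$$\int\|F_\xi\|_{L^2}^2\,\varpi\,d\xi\lesssim\|F\|^2_{L^2(\text{tile})},\qquad\int\|G_\xi\|_{L^2}^2\,\varpi\,d\xi\lesssim\|G\|^2_{L^2(\mathcal U(z_0))}.$$

The contribution of the tile is, up to a negligible error,
$$\int d\xi\iint e^{i\xi\Delta(x,y)}F_\xi(x)\,\hat k_y(\xi/b)\,G_\xi(y)\,dx\,dy .$$
The supports are covered by $O(1)$ pairs of cubes as in Proposition 5.3. Use that proposition for $be^{-\delta n/4}\le|\xi|\le be^{\delta n/4}$, and the bound on $\hat k_y$ for the other $\xi$. In both cases the inner integral is
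$$\lesssim e^{-cn}\varpi(\xi)\,V(z_0)^{1/2}\|F_\xi\|_{L^2}\|G_\xi\|_{L^2}.$$
So the tile contributes $O\big(e^{-cn}V(z_0)^{1/2}\|F\|_{L^2(\text{tile})}\|G\|_{L^2(\mathcal U(z_0))}\big)$.

Sum over the tiles by the Cauchy–Schwarz inequality and Lemma 6.4. The total is $O(\sqrt n\,e^{-cn}\|F\|_{L^2}\|G\|_{L^2})$. ∎

## 7. Proof of Theorem A

By Theorem 1.2 we may assume $\lambda^c=0$. Theorem B gives smoothing for bounded functions. To iterate it we must also prevent concentration on small sets, which we do using Proposition 6.1 and Lemma 5.2(b). All functions in this section are real, and $f_*\psi=\psi\circ f^{-1}$.

### 7.1. Averaging along plaques

Take a smooth partition of unity $(\chi_a)$ with small supports, each at the center of a unit ball $\mathbb B_a$. Choose smooth bumps $\tilde\chi_a$ equal to $1$ near $\operatorname{supp}\chi_a$. Put
$$\mathcal A^s\varphi=\sum_a\chi_aF_a .$$
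On a stable plaque of $\mathbb B_a$ meeting $\operatorname{supp}\chi_a$, the value of $F_a$ is the average of $\varphi$ with respect to the conditional measure weighted by $\tilde\chi_a$. On other plaques $F_a=0$. Define $\mathcal A^u$ in the same way, and let $P$ be the adjoint of $\mathcal A^s$.

These operators are positive and bounded on every $L^p$. They map $C^\vartheta$ to $C^{\theta\vartheta}$. Since $\varphi\circ f^n$ is almost constant on stable plaques,
$$|\langle f_*^n(\psi-P\psi),\varphi\rangle|\lesssim e^{-n}\|\psi\|_{L^2}\|\varphi\|_{C^1}.\tag{7.1}$$

**Lemma 7.1.** *There is $\eta_0\in(0,1)$ such that, for all $t\ge0$,*
$$\|Pf_*^t\psi\|_{H^{\eta_0}}\lesssim\|\psi\|_{L^\infty}+e^{-t}\|\psi\|_{C^1}.$$

*Proof.* The difference $f^t_*\psi-\mathcal A^uf_*^t\psi$ has sup norm $O(e^{-10t}\|\psi\|_{C^1})$ and Hölder norm $O(e^{Ct}\|\psi\|_{C^1})$. By interpolation, its image under $P$ satisfies the required bound for small $\eta_0$.

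The function $\mathcal A^uf^t_*\psi$ is a finite sum of terms $\chi'G$, with $G$ constant on unstable plaques and bounded by $\|\psi\|_{L^\infty}$. In each chart, write $\chi'G$ as a smooth function plus $\sum_b\zeta_b*(\chi'G)$, over dyadic $b$. By Theorem B and duality, the local term of $P$ maps the $b$-th summand to a function of $L^2$ norm $O(b^{-\eta}\|\psi\|_{L^\infty})$. Its Hölder norm is $O(b\|\psi\|_{L^\infty})$. So the series converges in $H^{\eta_0}$ for small $\eta_0$. ∎

**Lemma 7.2.** *For every $\varepsilon>0$ there are $C_5$ and $\eta_1>0$ with the following property. Let $\|\psi\|_{L^2}\le1$ and $\|\psi\|_{C^1}\le b^{d+2}$, with $b$ large. For $t=\lceil C_5\log b\rceil$, the function $H=Pf^{3t}_*\psi$ satisfies*
$$\|H\,1_{\{|H|>b^\varepsilon\}}\|_{L^2}\lesssim b^{-\eta_1}.$$

*Proof.* Let $F_0\ge0$ be supported on $\{|H|>b^\varepsilon\}$, with $\|F_0\|_{L^2}=1$. Then $\|F_0\|_{L^1}\lesssim b^{-\varepsilon}$. By positivity it suffices to bound
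$$\int(\mathcal A^sF_0)\circ f^{3t}\,|\psi|\,dm .$$

Put $\varepsilon_*=\varepsilon/(2d)$ and $A=(d+3)/\eta$. Let $\mathcal G$ be the intersection of the sets $\mathcal G_n$ associated with the frequencies $b'\in[b^{\varepsilon_*},b^A]$. Take $C_5$ large. By Lemma 5.2(b), outside a set of volume $b^{-2d-6}$ every orbit visits $\mathcal G$ at some time $i\in[t,2t]$. The exceptional set contributes $O(b^{-1})$. The rest is at most
$$\sum_{i=t}^{2t}\sum_a\int_{\mathcal G}\chi_a\,\big((\mathcal A^sF_0)\circ f^{3t-i}\big)\,\big(|\psi|\circ f^{-i}\big)\,dm .$$

Fix $i$ and $a$. Let $F$ be the supremum of $(\mathcal A^sF_0)\circ f^{3t-i}$ on each stable plaque of $\mathbb B_a$ meeting $\mathcal G$, and zero on the other plaques. Define $G$ in the same way from $|\psi|\circ f^{-i}$ and unstable plaques.

The map $f^{3t-i}$ sends a stable plaque to a very small piece of a leaf, and $\mathcal A^sF_0$ is a finite sum of cutoffs times plaque-constant functions. So $\|F\|_{L^1}\lesssim b^{-\varepsilon}$ and $\|F\|_{L^2}\lesssim1$. The function $|\psi|\circ f^{-i}$ varies by at most $1$ on unstable plaques. So $\|G\|_{L^2}\lesssim1$ and $\|G\|_{L^\infty}\le b^{d+2}$.

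The term under consideration is at most $\int\chi_aF\,\tilde\chi_aG\,dm$. Decompose $\tilde\chi_aG$ into dyadic frequencies.

- The frequencies below $b^{\varepsilon_*}$ contribute $O(b^{d\varepsilon_*}\|F\|_{L^1}\|G\|_{L^1})=O(b^{-\varepsilon/2})$.
- Those in $[b^{\varepsilon_*},b^A]$ contribute $O(b^{-\eta\varepsilon_*})$, by Proposition 6.1.
- Those above $b^A$ contribute $O(b^{-A\eta}b^{d+2})=O(b^{-1})$, by Theorem B.

There are $O(\log b)$ terms, so the lemma follows. ∎

### 7.2. Conclusion

Fix $\varphi$ with $\int\varphi\,dm=0$ and $\|\varphi\|_{C^1}\le1$. For a small $\beta>0$, fixed below, put
$$\mathcal C(n)=\sup\{|\langle f_*^n\psi,\varphi\rangle|:\|\psi\|_{H^\beta}\le1\},$$
and set $\mathcal C(n)=0$ for $n<0$. All constants below are independent of $\varphi$.

**High frequencies.** Let $\psi$ and $H$ be as in Lemma 7.2, with $\varepsilon=\eta_0/2$. By Lemma 7.1, $\|H\|_{H^{\eta_0}}\lesssim b^{d+2}$.

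Truncate $H$ at $\pm b^\varepsilon$. Truncation is bounded on $H^{\eta_0}$, and the part removed has $L^2$ norm $O(b^{-\eta_1})$. Fix $\beta<\eta_0/2$ so small that, by interpolation, this part has $H^\beta$ norm $O(1)$.

Next mollify the truncated function at the scale of a sufficiently large negative power of $b$. This again removes a function of $H^\beta$ norm $O(1)$. Thus $H=H'+H''$, where
$$\|H'\|_{H^\beta}\lesssim1,\qquad\|H''\|_{L^2}\lesssim1,\qquad\|H''\|_{L^\infty}\lesssim b^\varepsilon,\qquad\|H''\|_{C^1}\le b^C .$$

For $t'=\lceil C\log b\rceil$, Lemma 7.1 gives $\|Pf_*^{t'}H''\|_{H^{\eta_0}}\lesssim b^\varepsilon$. By interpolation,
$$\|Pf_*^{t'}H''\|_{H^\beta}\lesssim b^{\varepsilon\beta/\eta_0}=b^{\beta/2}.$$
Applying (7.1) twice, we obtain times $1\le t_b\le t_b'\le C_6\log b$, independent of $\psi$, such that
$$|\langle f^n_*\psi,\varphi\rangle|\lesssim\mathcal C(n-t_b)+b^{\beta/2}\mathcal C(n-t_b')+e^{-(n-t'_b)}.\tag{7.2}$$
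For $n<t_b'$ this is trivially true because of the last term.

Now let $\|\psi\|_{H^\beta}\le1$. Using the Laplacian, decompose $\psi$ into its mean, a mean-zero part $\psi_0$ of frequency at most $b_0$, and dyadic pieces $\psi_b$ with $b>b_0$. The mean does not contribute. Up to a constant factor, $b^\beta\psi_b$ satisfies the hypotheses of Lemma 7.2. So (7.2) applies to it. Fix $b_0$ so large that the constant in these estimates, multiplied by $\sum_{b>b_0}b^{-\beta/4}$, is at most $1/8$.

**Low frequencies.** The functions $\psi_0$ range over a bounded subset of a finite-dimensional space of smooth functions. By Lemma 7.1, the functions $Pf_*^t\psi_0$ are bounded in $H^{\eta_0}$. By mixing they converge weakly to $0$. The embedding $H^{\eta_0}\subset H^\beta$ is compact, so they converge to $0$ in $H^\beta$, uniformly in $\psi_0$.

Fix $t_0\ge1$ with $\|Pf_*^{t_0}\psi_0\|_{H^\beta}\le1/4$. By (7.1),
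$$|\langle f_*^n\psi_0,\varphi\rangle|\le\tfrac14\mathcal C(n-t_0)+Ce^{-(n-t_0)}.$$

**The induction.** Choose $c\in(0,1)$ with $cC_6\le\beta/4$ and $e^{ct_0}\le2$. Put $\mathcal M_n=\max_{k\le n}e^{ck}\mathcal C(k)$. Each term $e^{-(n-t)}$ above may be replaced by $e^{-c(n-t)}$, since the estimates are trivial for $n<t$. Adding the contributions of all frequencies gives
$$e^{cn}\mathcal C(n)\le\tfrac12\mathcal M_n+\tfrac14\mathcal M_n+C .$$
Hence $\mathcal M_n\le4C$ for all $n$, that is, $\mathcal C(n)\lesssim e^{-cn}$.

This proves exponential decay for Lipschitz observables under the iterate of $f$ fixed in Section 2.1, and hence under $f$. Approximating Hölder functions by Lipschitz ones completes the proof of Theorem A. ∎
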